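\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tO}{\widetilde O}

\begin{document}
\title{An augmented Lagrangian walk for sampling polytopes\\ in a nearly linear number of steps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract.}
We present an affine-invariant random walk that samples a polytope with $m$ inequalities in $\R^n$, to total variation error $\epsilon$, in $O(m\ln^3(m/\epsilon))$ steps from the analytic center. Each step solves one weighted least-squares problem. The best earlier bounds known to us for barrier-based walks are of order $mn^{2/3}$ and $m^{1/3}n^{4/3}$, so the number of steps drops from $n^{5/3}$ to nearly $n$ when $m=O(n)$. The walk can be written in terms of the barrier augmented Lagrangian of nonlinear programming. The barrier acts on slack variables only, and a quadratic penalty ties the slacks to the constraints. With a scale-invariant penalty, the slacks can be integrated out exactly, and the law of the primal variable given the slacks is, up to a negligible average error, an unconstrained Gaussian. No Metropolis filter or differential equation is needed, and the step size depends only logarithmically on the size of the problem. From a warm start, the method also samples Gaussian and exponential distributions restricted to the polytope. As consequences, the volume can be estimated with $\tO(m/\epsilon^2)$ linear systems, and a random linear extension of a partial order with $n$ elements and $k$ generating relations can be drawn in time $\tO((n+k)^2)$.}

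\section{Introduction}

Sampling from a polytope is the basic operation in volume computation and in statistical inference under linear constraints. We consider the problem of drawing a point from the density
\begin{equation}\label{prob}
\pi_0(x)\propto e^{-f(x)}\quad\hbox{on}\quad P=\{x\in\R^n\,|\,c(x)=Ax-b>0\},
\end{equation}
where $A\in\R^{m\times n}$, the set $P$ is nonempty and bounded, and $f(x)=\frac12\|Rx\|^2+l^Tx$ is a convex quadratic function. In particular, $m>n$ and $A$ has rank $n$. The main case is the uniform distribution, $f=0$.

The sampling counterpart of the interior-point method is the Dikin walk of Kannan and Narayanan \cite{KN}. It is built on the logarithmic barrier and its Hessian,
\[
\phi(x)=-\sum_{i=1}^m\ln c_i(x),\qquad H(x)=A^TC(x)^{-2}A,\qquad C(x)=\diag(c(x)).
\]
It is affine invariant, so $P$ need not be rounded first. The isoperimetry of this metric allows a walk whose steps have covariance $hH(x)^{-1}$ to mix in about $m/h$ steps. The difficulty is the step size $h$. The Metropolis filter of the Dikin walk requires $h\approx1/n$, which gives $O(mn)$ steps. By following curved trajectories, Lee and Vempala reached $\tO(mn^{3/4})$ steps with the geodesic walk \cite{LV17} and $\tO(mn^{2/3})$ steps with Riemannian Hamiltonian Monte Carlo \cite{LV18}. These works leave open whether the power of $n$ can be removed, that is, whether $\tO(m)$ linear systems of interior-point type suffice to sample every polytope.

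In optimization, Liu, Dai, Huang and Sun \cite{LDHS} avoid the short steps imposed by a barrier through the function
\begin{equation}\label{LB}
f(x)-\mu\sum_{i=1}^m\ln z_i-s^T(c(x)-z)+\tfrac12\rho\|c(x)-z\|^2 .
\end{equation}
Only the slack vector $z$ has to be positive. It can be eliminated in closed form, one component at a time, and the subproblem in $x$ is unconstrained. Our sampler has a similar structure, with integration in place of minimization, and borrows the multiplier term.

\subsection{Our contributions}
We answer the above question in the affirmative. Firstly, we give a scale-invariant version of \eqref{LB} whose Gibbs measure has exactly the desired marginal in $x$. Given $z$, the law of $x$ is a Gaussian multiplied by a cutoff. The key result, Theorem \ref{key}, says that the cutoff can be ignored as soon as the penalty parameter is of order $\mu+\ln(m/\epsilon)$. For \eqref{prob} this corresponds to $h\approx1/\ln(m/\epsilon)$.

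Secondly, we prove that the resulting walk samples \eqref{prob} in $O(m\ln^2(m/\epsilon))$ steps from a warm start (Theorem \ref{warm}), and samples the uniform distribution in $O(m\ln^3(m/\epsilon))$ steps from the analytic center (Theorem \ref{cold}). A step solves a single linear system.

Thirdly, we estimate the volume to relative error $\epsilon$ with $\tO(m/\epsilon^2)$ linear systems (Theorem \ref{volume}), compared with $\tO(mn^{2/3}/\epsilon^2)$ steps in \cite{LV18}. Since the walk uses neither determinants nor leverage scores, fast solvers for structured systems apply directly (Corollary \ref{poset}).

The bounds are linear in $m$ and not in $n$. We claim no improvement for polytopes with $m\ge n^2$.

\subsection{Some related works}
Weighted barriers reduce the dependence on $m$. Chen, Dwivedi, Wainwright and Yu \cite{CDWY} obtained $O(m^{1/2}n^{3/2})$ and $\tO(n^{5/2})$ steps and conjectured $\tO(n^2)$, a bound pursued in \cite{LLV}. Gatmiry, Kelner and Vempala \cite{GKV} obtained $\tO(m^{1/3}n^{4/3})$ steps by Hamiltonian Monte Carlo with Lewis weights. All of these quantities, including $n^2$, exceed our bound by a polynomial factor when $m\le n^{2-\Omega(1)}$. Euclidean walks \cite{LoV,KVZ} have cheaper steps, but their mixing times depend on how well the body is rounded.

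Several of our ingredients have a history. Alternating between a variable and a noisy copy of it is the principle of the split Gibbs sampler \cite{VDC}, which was itself motivated by augmented Lagrangians, and of the proximal sampler \cite{LST,CCSW} and its non-Euclidean version \cite{GLLST}. Our spectral gap argument is of the type used for the latter methods. Bounding a failure probability on average under a warm start follows \cite{KVZ}. Gaussian mixtures are a classical means of data augmentation \cite{PS}, and so is drawing a Gaussian vector by a perturbed linear system \cite{PY}. The Brascamp--Lieb inequality was applied to barrier diffusions in continuous time in \cite{CLLMRS}. Cooling along the measures $e^{-\mu\phi}$ is taken from \cite{LV18}. The new elements are the scale-invariant augmentation and Theorem \ref{key}. For a recent use of \eqref{LB} in the complexity of optimization, see \cite{DDLZ}.

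\subsection{Organization and notations}
Section 2 constructs the augmented Lagrangian and section 3 states the walk. Convergence from a warm start and from a cold start is proved in sections 4 and 5. Section 6 treats linear extensions, and section 7 concludes.

We write $e$ for the vector of ones, $Z=\diag(z)$, $\|\cdot\|$ for the Euclidean norm, $\|d\|_M=(d^TMd)^{1/2}$, $\TV$ for the total variation distance and $\Phi$ for the standard normal distribution function. Constants in $O(\cdot)$ are absolute, and $\tO(\cdot)$ also hides powers of $\ln(m/\epsilon)$. We work in real arithmetic with access to uniform and normal random numbers. A {\em solve} is the solution of one linear system with matrix $R^TR+A^TDA$, where $D$ is positive and diagonal.

\section{A scale-invariant augmented Lagrangian}

For $\mu\ge0$, let $\pi_\mu$ be the probability measure on $P$ with density proportional to $e^{-f-\mu\phi}$. Throughout the paper the penalty parameter satisfies
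\begin{equation}\label{rho}
\rho\ge\max\{8(\mu+1),\,1024\}.
\end{equation}
In \eqref{LB} we give the $i$th constraint the multiplier $(\mu+1)/z_i$ and the penalty $\rho/z_i^2$. This yields
\begin{equation}\label{L}
L(x,z)=f(x)-\mu\sum_{i=1}^m\ln z_i-(\mu+1)\,e^T(Z^{-1}c(x)-e)+\tfrac12\rho\|Z^{-1}c(x)-e\|^2,
\end{equation}
which is defined for all $x\in\R^n$ and $z>0$ and is quadratic in $x$. Let
\[
\chi(u)=\big(\max\{0,\min\{1,\,2-4|u-1|\}\}\big)^2 .
\]
Thus $\chi(u)=1$ if $|u-1|\le\frac14$, and $\chi(u)=0$ if $|u-1|\ge\frac12$. We define a probability measure on pairs $(x,z)$ by
\begin{equation}\label{Pi}
\Pi(dx,dz)\propto e^{-L(x,z)}\prod_{i=1}^m\chi\Big(\frac{c_i(x)}{z_i}\Big)\,dx\prod_{i=1}^m\frac{dz_i}{z_i},
\end{equation}
and a probability density on $[\frac12,\frac32]$, with normalizing constant $N$, by
\[
p(u)=\chi(u)e^{-w(u)}/N,\qquad w(u)=\tfrac12\rho(u-1)^2-(\mu+1)(u-1-\ln u).
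\]
The first lemma eliminates the slack variables.

\begin{lem}\label{marg}
Under $\Pi$, the point $x$ has law $\pi_\mu$. The ratios $u_i=c_i(x)/z_i$ have density $p$ and are independent of each other and of $x$.
\end{lem}
\begin{proof}
The cutoff vanishes unless $x\in P$. For $x\in P$, substitute $z_i=c_i(x)/u_i$. Then $dz_i/z_i$ becomes $du_i/u_i$ and $z_i^\mu=c_i(x)^\mu u_i^{-\mu}$. The right-hand side of \eqref{Pi} becomes
\[
e^{-f(x)-\mu\phi(x)}dx\,\prod_{i=1}^m\chi(u_i)e^{-w(u_i)}du_i.\qedhere
\]
\end{proof}

The ratios stay close to one, and their Fisher information is of order $\rho$.

\begin{lem}\label{noise}
Let $u$ have density $p$, and put $\xi(u)=1+up'(u)/p(u)$. Then\\
(1) $\Pr(|u-1|>\frac18)\le2e^{-\rho/256}$;\\
(2) $\E\,\xi(u)=0$ and $\E\,\xi(u)^2\le19\rho$;\\
(3) $u$ can be drawn by rejection from $\mathcal N(1,2/\rho)$ with at most two trials on average.
\end{lem}
\begin{proof}
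We have $w(1)=w'(1)=0$, and by \eqref{rho}, $w''(u)=\rho-(\mu+1)/u^2\in[\rho/2,\rho]$ on $[\frac12,\frac32]$. With $t=u-1$, this gives $\rho t^2/4\le w\le\rho t^2/2$ and $|w'|\le\rho|t|$. Hence
\[
N\ge\int_{|t|\le1/4}e^{-\rho t^2/2}dt\ge0.99\sqrt{2\pi/\rho},
\]
so that, on $[\frac12,\frac32]$, the function $e^{-w}/N$ is at most twice the density of $\mathcal N(1,2/\rho)$. This proves (1). It also proves (3), with acceptance probability $\chi(u)e^{\rho t^2/4-w(u)}$.

The function $up(u)$ is Lipschitz and vanishes at both endpoints, so $\E\,\xi=\int(up)'du=0$. Since $(\chi')^2\le64\chi$, the bound on $e^{-w}/N$ gives $\E(\chi'/\chi)^2\le128$ and $\E(w')^2\le4\rho$. Therefore
\[
\E\,\xi^2=\Var(up'/p)\le\tfrac94\,\E(\chi'/\chi-w')^2\le\tfrac92(128+4\rho)\le19\rho.\qedhere
\]
\end{proof}

Let $\Pi_z$ be the conditional law of $x$ given $z$. Let $G_z$ be the Gaussian law on all of $\R^n$ with density proportional to $e^{-L(\cdot,z)}$. Its inverse covariance is
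\[
M_z=R^TR+\rho A^TZ^{-2}A .
\]
The law $\Pi_z$ is $G_z$ reweighted by the cutoff in \eqref{Pi}. We have no direct bound on the position of the mean of $G_z$, and we shall not need one. Lemma \ref{marg} shows that $\Pi_z$ usually puts little mass near the edge of the cutoff. Gaussian isoperimetry then implies that there was almost nothing to cut off.

\begin{thm}\label{key}
If $z$ has its marginal law under $\Pi$, then
\[
\E\,\TV(G_z,\Pi_z)\le\delta:=5m\,e^{-\rho/256}.
\]
\end{thm}
\begin{proof}
Put $B_r(z)=\{x\,|\,\|Z^{-1}c(x)-e\|_\infty\le r\}$, and call $z$ good if $\Pi_z(B_{1/8})\ge\frac12$. By Lemmas \ref{marg} and \ref{noise} (1),
\[
\E\,[1-\Pi_z(B_{1/8})]=\Pr(\|u-e\|_\infty>\tfrac18)\le2m\,e^{-\rho/256}.
\]
By Markov's inequality, $z$ is good except with probability $4m\,e^{-\rho/256}$.

Fix a good $z$. The cutoff equals one on $B_{1/4}$, so
\begin{equation}\label{half}
\frac{G_z(B_{1/8})}{G_z(B_{1/4})}=\frac{\Pi_z(B_{1/8})}{\Pi_z(B_{1/4})}\ge\frac12 .
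\end{equation}
For every $d$ we have $\|Z^{-1}Ad\|_\infty\le\|d\|_{M_z}/\sqrt\rho$. Thus $B_{1/4}$ contains the neighborhood of $B_{1/8}$ of radius $r=\sqrt\rho/8\ge4$ in the norm $\|\cdot\|_{M_z}$, for which $G_z$ is a standard Gaussian. Write $G_z(B_{1/8})=\Phi(a)$. The Gaussian isoperimetric inequality \cite{Bor} states that the $r$-neighborhood of a set of measure $\Phi(a)$ has measure at least $\Phi(a+r)$. Together with \eqref{half}, it gives
\[
\Phi(a+r)\le G_z(B_{1/4})\le2\Phi(a).
\]
Since $\Phi$ is log-concave, the ratio $\Phi(a+r)/\Phi(a)$ is nonincreasing in $a$. At $a=-1$ it is at least $\Phi(3)/\Phi(-1)>2$. Hence $a>-1$, and
\[
1-G_z(B_{1/4})\le1-\Phi(r-1)\le e^{-(3r/4)^2/2}\le e^{-\rho/256}.
\]
The cutoff is at most one, so the density of $\Pi_z$ is at least that of $G_z$ on $B_{1/4}$. It follows that $\TV(G_z,\Pi_z)\le e^{-\rho/256}$. Adding the probability that $z$ is not good completes the proof.
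\end{proof}

\section{An augmented Lagrangian walk}

The Gibbs sampler for $\Pi$ draws $z$ given $x$ and then a new $x$ from $\Pi_z$. We denote its transition kernel on $P$ by $T$. It is reversible with respect to $\pi_\mu$. Our algorithm replaces $\Pi_z$ by $G_z$.

\begin{algorithm}[h]
\caption{The augmented Lagrangian walk for $\pi_\mu$}\label{alg}
\begin{description}
\item[Given] $x\in P$, $\mu\ge0$, $\rho$ satisfying \eqref{rho}, and an integer $K$. Repeat $K$ times:
\item[Step 1] ({\bf Draw the slack variables}). Draw $u_1,\ldots,u_m$ independently from $p$, and set $z_i=c_i(x)/u_i$.
\item[Step 2] ({\bf Draw the primal variables}). Draw independent standard normal vectors $g$ and $g'$, and solve
\begin{equation}\label{step}
M_zd=-\nabla f(x)+R^Tg'+A^TZ^{-1}\big((\mu+1)e-\rho(u-e)+\sqrt\rho\,g\big).
\end{equation}
\item[Step 3] ({\bf Update}). If $x+d\in P$, set $x:=x+d$.
\end{description}
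\end{algorithm}

Equation \eqref{step} is the Newton equation for minimizing $L(\cdot,z)$, with a random right-hand side. Let $Q$ be the kernel of one step of Algorithm \ref{alg}. It does not preserve $\pi_\mu$ exactly, but it is close to $T$ on average.

\begin{lem}\label{couple}
Given $x$ and $z$, the proposal $x+d$ has law $G_z$. Moreover, there is a function $\Delta:P\to[0,1]$ with $\E_{\pi_\mu}\Delta\le\delta$ such that the proposal from $x$ can be coupled to equal a step of $T$ from $x$, except with probability $\Delta(x)$. In particular, $\TV(Q(x,\cdot),T(x,\cdot))\le\Delta(x)$.
\end{lem}
\begin{proof}
The right-hand side of \eqref{step} is $-\nabla_xL(x,z)$ plus a centered Gaussian vector with covariance $M_z$. Hence $x+d$ is the minimizer of $L(\cdot,z)$ plus a centered Gaussian vector with covariance $M_z^{-1}$, which is the first claim.

Put $\Delta(x)=\E[\TV(G_z,\Pi_z)\,|\,x]$. Use the same $z$ in both kernels and couple $G_z$ and $\Pi_z$ optimally. When the two draws agree, the proposal lies in $B_{1/2}(z)\subset P$ and is accepted. Theorem \ref{key} gives $\E_{\pi_\mu}\Delta\le\delta$.
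\end{proof}

\section{Convergence from a warm start}

We begin with a known Poincar\'e inequality for the barrier metric. Put
\[
\kappa=\min\{16m,\,1/\mu\},\qquad\hbox{with }1/0=\infty.
\]

\begin{lem}\label{poin}
Every continuously differentiable $F\in L^2(\pi_\mu)$ satisfies
\[
\Var_{\pi_\mu}F\le\kappa\,\E_{\pi_\mu}[\nabla F^TH^{-1}\nabla F].
\]
\end{lem}
\begin{proof}
For a density proportional to $e^{-U}$ on an open convex set with $\nabla^2U\succ0$, the Brascamp--Lieb inequality \cite{BL} states that $\Var F\le\E[\nabla F^T(\nabla^2U)^{-1}\nabla F]$. Here $\nabla^2U\succeq\mu H$, which gives the constant $1/\mu$.

For the constant $16m$ we argue as in \cite{KN}. Let $d_P$ be the cross-ratio distance of $P$. By \cite{LoV}, every log-concave probability measure $\pi$ on $P$ and every measurable partition $P=S_1\cup S_2\cup S_3$ satisfy
\[
\pi(S_3)\ge d_P(S_1,S_2)\,\pi(S_1)\,\pi(S_2).
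\]
The Hilbert distance $\ln(1+d_P)$ between two points is the length of the segment joining them, when a direction $d$ at $x$ is given the norm $\max_iv_i+\max_i(-v_i)$ with $v=C(x)^{-1}Ad$. Both maxima are nonnegative because $P$ is bounded. So this norm is at least $\|v\|_\infty\ge\|d\|_{H(x)}/\sqrt m$, and $d_P$ is at least $m^{-1/2}$ times the Riemannian distance defined by $H$. Thus the Cheeger constant $\psi$ of $\pi_\mu$ in this metric is at least $1/(2\sqrt m)$. Cheeger's inequality bounds the Poincar\'e constant by $4/\psi^2\le16m$.
\end{proof}

Averaging over the slack variables smooths a function in the same metric.

\begin{lem}\label{grad}
Let $h(z)$ be bounded and measurable, and let $F(x)=\E[h(z)\,|\,x]$. Then $F(x)=S(\ln c(x))$ for a continuously differentiable function $S$ on $\R^m$, and
\[
\nabla F(x)^TH(x)^{-1}\nabla F(x)\le\|\nabla S(\ln c(x))\|^2\le19\rho\,\Var(h(z)\,|\,x).
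\]
\end{lem}
\begin{proof}
Define $S(y)=\E\,h(e^{y_1}/u_1,\ldots,e^{y_m}/u_m)$. The density $q(t)=e^tp(e^t)$ of $\ln u_i$ is Lipschitz with compact support, and $q'(t)=\xi(e^t)q(t)$ almost everywhere. As $S$ is the convolution of a bounded function with $\prod_iq(y_i)$, it is continuously differentiable, and $\partial_iS=\E[h\,\xi(u_i)]$. By Lemma \ref{noise} (2), the variables $\xi(u_i)$ are centered, orthogonal, and of variance at most $19\rho$. Bessel's inequality gives the second bound. The first holds because $\nabla F=A^TC^{-1}\nabla S$ and $C^{-1}AH^{-1}A^TC^{-1}$ is an orthogonal projection.
\end{proof}

The two lemmas combine into a spectral gap.

\begin{lem}\label{gap}
On the mean-zero functions in $L^2(\pi_\mu)$, the operator $T$ is positive semidefinite and has norm at most $1-\gamma$, where $\gamma=1/(20\rho\kappa)$.
\end{lem}
\begin{proof}
With $h$ and $F$ as in Lemma \ref{grad}, the law of total variance gives
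\[
\Var F\le19\rho\kappa\,\E\Var(h\,|\,x)=19\rho\kappa\,(\Var h-\Var F).
\]
Since $\rho\kappa\ge1$ by \eqref{rho}, we obtain $\Var F\le(1-\gamma)\Var h$. Bounded functions are dense, so the operator $\mathcal U:h\mapsto\E[h\,|\,x]$ between the mean-zero $L^2$ spaces of $z$ and $x$ has $\|\mathcal U\|^2\le1-\gamma$. Its adjoint is conditional expectation given $z$, and therefore $T=\mathcal U\mathcal U^*$.
\end{proof}

We can now state the main result of this section.

\begin{thm}\label{warm}
There is an absolute constant $C_0$ with the following property. Let the starting point have a law $\nu$ with $\|d\nu/d\pi_\mu\|_{L^2(\pi_\mu)}\le W$, and let $0<\epsilon\le\frac12$. Run Algorithm \ref{alg} with
\[
\rho=8(\mu+1)+C_0\ln(mW/\epsilon),\qquad K=\lceil\gamma^{-1}\ln(2W/\epsilon)\rceil .
\]
Then $\TV(\nu Q^K,\pi_\mu)\le\epsilon$, and
\[
K=O\big(\max\{1,\min\{m,1/\mu\}\}\,\ln^2(mW/\epsilon)\big).
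\]
In particular, problem \eqref{prob} takes $O(m\ln^2(mW/\epsilon))$ solves.
\end{thm}
\begin{proof}
By reversibility, the density of $\nu T^k$ with respect to $\pi_\mu$ is $T^k(d\nu/d\pi_\mu)$. Its $L^2$ norm is at most $W$, and Lemma \ref{gap} gives $\TV(\nu T^K,\pi_\mu)\le W(1-\gamma)^K\le\epsilon/2$.

Start the chains $Q$ and $T$ from the same point and couple them by Lemma \ref{couple}. By the Cauchy--Schwarz inequality and $\Delta^2\le\Delta$, the coupling first fails at step $k+1$ with probability at most $\E_{\nu T^k}\Delta\le W\sqrt\delta$. Since $K=O(\rho m\ln(2W/\epsilon))$, the total failure probability is at most
\[
KW\sqrt\delta=O\big(m^{3/2}W\ln(2W/\epsilon)\,e^{-\rho/1024}\big),
\]
which is at most $\epsilon/2$ if $C_0$ is large enough. The bound on $K$ follows from $\mu\kappa\le1$.
\end{proof}

The gap in Lemma \ref{gap} has the right order for $\mu=0$. Take $f=0$ and $P=(0,1)$, described by $x>0$, $1-x>0$ and $m-2$ copies of $1+x>0$. Then $z_i\le4$ and $M_z\ge\rho(m-2)/16$. As $\chi$ is log-concave, $\Var(x\,|\,z)\le1/M_z$. The gap is at most $\E\Var(x\,|\,z)/\Var x\le192/(\rho(m-2))$.

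\section{Convergence from a cold start}

We now remove the warm start by decreasing $\mu$ from a large value to zero.

\begin{ass}\label{ass}
We have $f=0$, and a point of $P$ is given at which the Newton decrement $\|\nabla\phi\|_{H^{-1}}$ is at most $\frac14$.
\end{ass}

Path following finds such a point from any $\bar x\in P$ with $O(\sqrt m\ln(m\sigma))$ solves, where $\sigma=\max_i\sup_{x\in P}c_i(x)/c_i(\bar x)$; see \cite{NN}.

Fix $0<\epsilon\le\frac12$ and a sufficiently large absolute constant $C_1$, and put
\[
\Lambda=\ln(m/\epsilon),\qquad\eta=(\epsilon/m)^{C_1},\qquad\ell=16n/\eta,\qquad\mu_0=(2\ell^3/\eta)^2 .
\]
A further $O(\ln\Lambda)$ Newton steps give a point $x_0$ with decrement at most $1/\mu_0$. We subtract a constant from $\phi$ so that $\phi(x_0)=0$. By self-concordance \cite{NN}, $\phi\ge-1$ on $P$. Let
\[
V(\mu)=\int_Pe^{-\mu\phi(x)}dx,\qquad\hbox{so that}\quad V(0)=\vol P .
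\]
At $\mu_0$ the target is almost Gaussian.

\begin{lem}\label{start}
The law $\mathcal N(x_0,(\mu_0H(x_0))^{-1})$ is within $4\eta$ of $\pi_{\mu_0}$ in total variation. Moreover, $|V(\mu_0)/V_0-1|\le4\eta$, where $V_0=(2\pi/\mu_0)^{n/2}\det H(x_0)^{-1/2}$.
\end{lem}
\begin{proof}
Let $U(y)=\mu_0\phi(x_0+(\mu_0H(x_0))^{-1/2}y)$, with $\phi=\infty$ outside $P$. For $|t|\le\frac12$ we have $|\ln(1+t)-t+t^2/2|\le|t|^3$. Hence, for $\|y\|\le\ell$,
\[
\big|U(y)-\tfrac12\|y\|^2\big|\le(\|y\|+\|y\|^3)/\sqrt{\mu_0}\le\eta .
\]
Since $U$ is convex and $U(0)=0$, it follows that $U(y)\ge\ell\|y\|/4$ for $\|y\|\ge\ell$. Thus
\[
\int_{\|y\|>\ell}e^{-U}dy\le e^{-\ell^2/8}\int_{\R^n} e^{-\ell\|y\|_1/(8\sqrt n)}dy=e^{-\ell^2/8}(16\sqrt n/\ell)^n\le\eta .
\]
The standard Gaussian measure of $\{\|y\|>\ell\}$ is at most $n/\ell^2\le\eta$. Altogether $\int|e^{-U}-e^{-\|y\|^2/2}|\,dy\le4\eta(2\pi)^{n/2}$, which gives both claims.
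\end{proof}

The barrier parameter is updated by
\begin{equation}\label{sched}
r_j=\big(\max\{1,\,m\min\{\mu_j,1\}\}\big)^{-1/2},\qquad
\mu_{j+1}=\begin{cases}\mu_j/(1+r_j),&\hbox{if }\mu_j>1/(m\ln2n);\\ 0,&\hbox{otherwise.}\end{cases}
\end{equation}
Let $J$ be the first index with $\mu_J=0$. The numbers $r_j$ are nondecreasing and lie in $[m^{-1/2},1]$, and
\begin{equation}\label{relax}
\max\{1,\min\{m,1/\mu_j\}\}=mr_j^2 .
\end{equation}
Each target is a warm start for the next one.

\begin{lem}\label{cool}
(1) $\sum_{j=0}^Jr_j=O(\Lambda)$, and hence $J=O(\sqrt m\Lambda)$.\\
(2) For $0\le j<J$, the density $d\pi_{\mu_j}/d\pi_{\mu_{j+1}}$ has norm at most $4$ in $L^2(\pi_{\mu_{j+1}})$.
\end{lem}
\begin{proof}
(1) For $j\le J-2$ we have $r_j\le2\ln(1+r_j)=2\ln(\mu_j/\mu_{j+1})$. The sum telescopes, and $\mu_{J-1}\ge1/(2m\ln2n)$.

(2) For $\mu>0$ we have $(\ln V)''(\mu)=\Var_{\pi_\mu}\phi$. Since $\nabla\phi^TH^{-1}\nabla\phi\le m$, Lemma \ref{poin} bounds this by $m/\mu$. It is also at most $n/\mu^2$, because the logarithm of a log-concave density on $\R^n$ has variance at most $n$ under that density \cite{FMW}. So $(\ln V)''(\mu)\le m\min\{\mu,1\}/\mu^2$, and this bound decreases in $\mu$.

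Let $j\le J-2$ and $\theta=\mu_j-\mu_{j+1}=r_j\mu_{j+1}$. For $\mu\ge\mu_{j+1}$ we obtain $(\ln V)''(\mu)\le(r_{j+1}\mu_{j+1})^{-2}\le\theta^{-2}$. The squared norm in question is therefore
\[
\frac{V(\mu_j+\theta)V(\mu_j-\theta)}{V(\mu_j)^2}\le\exp(1).
\]

Finally, let $\mu=\mu_{J-1}\le1/(m\ln2n)$. The set $x_0+(1-\frac1{2n})(P-x_0)$ has at least half the volume of $P$. On this set $c(x)\ge c(x_0)/(2n)$, so $\mu\phi\le1$. Hence $V(0)/V(\mu)\le2\exp(1)$. Since $\mu\phi\ge-1$, we get $d\pi_\mu/d\pi_0\le2\exp(2)<16$. A probability density bounded by $16$ has $L^2$ norm at most $4$.
\end{proof}

\subsection{Uniform sampling}
A {\em run to stage $j$} is the following procedure. Draw a point from the Gaussian in Lemma \ref{start}, which takes one solve, and replace it by $x_0$ if it is outside $P$. Then, for $i=1,\ldots,j$, apply Algorithm \ref{alg} with $\mu=\mu_i$ and with the parameters of Theorem \ref{warm} for $W=4$ and accuracy $\eta$.

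\begin{thm}\label{cold}
Under Assumption \ref{ass}, a run to stage $j$ takes $O(mr_j\Lambda^3)$ solves, and its output is within $(j+4)\eta$ of $\pi_{\mu_j}$ in total variation. In particular, $O(m\ln^3(m/\epsilon))$ solves produce a point whose law is within $\epsilon$ of the uniform distribution on $P$.
\end{thm}
\begin{proof}
By Lemma \ref{cool} (2) and Theorem \ref{warm}, stage $i$ maps $\pi_{\mu_{i-1}}$ to a law within $\eta$ of $\pi_{\mu_i}$. Markov kernels do not increase total variation distance, so these errors and that of Lemma \ref{start} add up. By \eqref{relax}, stage $i$ takes $O(mr_i^2\Lambda^2)$ solves, and
\[
\sum_{i\le j}r_i^2\le r_j\sum_{i\le j}r_i=O(r_j\Lambda).
\]
For $j=J$ we have $r_J=1$, and $(J+4)\eta\le\epsilon$ if $C_1$ is large enough.
\end{proof}

\subsection{Volume computation}
For $1\le j\le J$, put $Y_j(x)=\exp(-(\mu_{j-1}-\mu_j)\phi(x))$ and $y_j=\E_{\pi_{\mu_j}}Y_j$. Then $y_j=V(\mu_{j-1})/V(\mu_j)$, so
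\begin{equation}\label{tele}
\vol P=V(\mu_0)/(y_1\cdots y_J).
\end{equation}

\begin{thm}\label{volume}
Under Assumption \ref{ass}, $\vol P$ can be estimated to relative error $\epsilon$, with probability at least $3/4$, by $O(m\Lambda^4+m\Lambda^3/\epsilon^2)$ solves and one evaluation of $\det H(x_0)$.
\end{thm}
\begin{proof}
For each $j$, independently, perform a run to stage $j$. Continue Algorithm \ref{alg} at $\mu_j$ for another $N_j=\lceil C_2mr_j\Lambda^2/\epsilon^2\rceil$ steps, where $C_2$ is a constant, and let $\hat y_j$ be the average of $Y_j$ over these steps. Return $V_0/(\hat y_1\cdots\hat y_J)$. The number of solves follows from Theorem \ref{cold} and Lemma \ref{cool} (1).

Suppose first that the averages are taken over stationary trajectories of the kernels $T$. Then $\E\hat y_j=y_j$. The function $Y_j/y_j$ is the density $d\pi_{\mu_{j-1}}/d\pi_{\mu_j}$, so its variance is at most $16$. The gap at stage $j$ satisfies $1/\gamma_j=O(mr_j^2\Lambda)$. Summing the covariances along the trajectory by Lemma \ref{gap}, we get
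\[
\Var(\hat y_j/y_j)\le\frac{32}{\gamma_jN_j}=O\Big(\frac{\epsilon^2r_j}{C_2\Lambda}\Big).
\]
By independence and Lemma \ref{cool} (1), the product $\prod_j\hat y_j/y_j$ has mean one and variance at most $\epsilon^2/100$, provided that $C_2$ is a large enough multiple of $C_1^2$. By Chebyshev's inequality it lies within $\epsilon/3$ of one with probability at least $0.9$. In that event \eqref{tele} and Lemma \ref{start} give the required accuracy.

By Theorem \ref{cold} and Lemma \ref{couple}, the actual trajectories can be coupled with the stationary ones, except with probability $\sum_j((j+4)\eta+N_j\delta_j)$. Here $\delta_j$ is the value of $\delta$ at stage $j$, and $\delta_j\le\eta$ by the proof of Theorem \ref{warm}. The sum is below $0.1$ if $C_1$ is large enough.
\end{proof}

\section{An application to linear extensions}

Consider a partial order on $\{1,\ldots,n\}$ generated by $k$ relations $a\prec b$. Its order polytope is given by $0<x_a<1$ for all $a$ and $x_a<x_b$ for the $k$ relations, so $m=2n+k$. Up to a null set, it is the union of one simplex of volume $1/n!$ for each linear extension \cite{St}. Sorting the coordinates of a uniform point therefore gives a uniform linear extension. For comparison, the Markov chain of Bubley and Dyer \cite{BD} samples in $\tO(n^3)$ steps, and the counting algorithm of \cite{BGHP} takes time $\tO(n^5/\epsilon^2)$.

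\begin{cor}\label{poset}
A linear extension within total variation distance $\epsilon$ of uniform can be drawn in expected time $\tO((n+k)^2)$. The number of linear extensions can be estimated to relative error $\epsilon$, with probability at least $2/3$, in expected time $\tO((n+k)^2/\epsilon^2)$.
\end{cor}
\begin{proof}
Every matrix $M=A^TDA$ is positive definite and diagonally dominant, with nonpositive off-diagonal entries and $O(m)$ nonzeros. For $\zeta=(\epsilon/m)^{O(1)}$, the solver of \cite{ST} returns, in expected time $\tO(m)$ and with probability at least $1-\zeta$, an approximation $\tilde d$ to the solution $d$ with $\|\tilde d-d\|_M\le\zeta\|d\|_M$. The determinant can be estimated to relative error $\epsilon/10$, with high probability, in time $\tO(n^2/\epsilon^2)$ \cite{DPPR}. A topological ordering gives a point with all slacks at least $1/(n+1)$. From it, $x_0$ is found by $\tO(\sqrt m)$ Newton steps, for which such approximate solves suffice \cite{DS}.

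Apply Theorems \ref{cold} and \ref{volume} with accuracy $\epsilon/2$. It remains to compare the exact walk with the walk that uses approximate solves. The exact proposal $x'=x+d$ depends only on $z$ and $g$. By the couplings above, all exact proposals lie in their sets $B_{1/2}(z)$, except with probability $\eta\,(m/\epsilon)^{O(1)}$, where the exponent does not depend on $C_1$.

Suppose that both walks have the same $z$ and $g$, and that $x'\in B_{1/2}(z)$. The current point of the approximate walk also lies in $B_{1/2}(z)$, so its system has a solution with $\|Z^{-1}Ad\|\le\sqrt m$. Its proposal $\tilde x'$ therefore lies in $P$ and satisfies
\[
\|\ln c(\tilde x')-\ln c(x')\|\le4\zeta\sqrt m .
\]
The bound on $\nabla S$ in Lemma \ref{grad} holds on all of $\R^m$. Applied to indicator functions, it shows that the laws of the next slack vectors differ by $O(\zeta\sqrt{\rho m})$ in total variation. The initial Gaussian draw is handled in the same way. The number of steps, $\mu_0$ and all values of $\rho$ are polynomial in $m/\epsilon$. Hence, for $\zeta$ a large enough power of $\epsilon/m$, the two walks can be coupled, except with probability $\epsilon/100$, to use the same slack vectors throughout. In that event the two volume estimates differ by a factor $1+O(\mu_0m\zeta)$.

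The two final points then differ by $O(\zeta\sqrt m)$ in each coordinate. The sorted coordinates of a uniform point of $P$ are distributed as uniform order statistics, so two of them are this close with probability $O(n^2\zeta\sqrt m)$. Otherwise both points give the same linear extension.
\end{proof}

The sampling bound improves on $n^3$ whenever $k\le n^{3/2-\Omega(1)}$. It is nearly quadratic for partial orders with $O(n)$ cover relations.

\section{Conclusion}

Placing the barrier on separate slack variables, and tying them to the constraints by a scale-invariant penalty, turns the sampling of a polytope into a sequence of unconstrained Gaussian draws. The step size in the barrier metric is then inverse logarithmic. As a result, $\tO(m)$ linear systems suffice for sampling and $\tO(m/\epsilon^2)$ for the volume. The example after Theorem \ref{warm} shows that the relaxation time of the underlying Gibbs sampler can indeed be of order $\rho m$. We do not know whether weights can replace $m$ by $n$, or whether a non-reversible version can reach the $\tO(\sqrt m)$ steps of interior-point optimization.

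\end{document}
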